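\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage{hyperref}

\newcommand{\GF}{\mathrm{GF}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\inn}[2]{\langle #1,#2\rangle}
\newcommand{\nm}[1]{\lVert #1\rVert}
\newcommand{\fr}[1]{\langle #1\rangle}
\newcommand{\claim}[1]{\medskip\noindent\textbf{Claim #1.}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Tensors and quantum states with an excluded minor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A minor of a tensor is obtained by contracting some of its indices with vectors and applying linear maps to the others.
This extends the vertex-minor relation from graph states to arbitrary quantum states.

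We prove that for every tensor $H$ of format $2\times\cdots\times2$, the tensors with no minor isomorphic to $H$ have arithmetic circuits of polynomial size, which can be found from polynomially many values.
As a corollary, every family of quantum states can produce all states of qubits by local operations, or measurement-based computation on it can be simulated classically from a description of polynomial size and one sample.
A second corollary is that a quantum circuit can be simulated in randomized polynomial time if its intermediate states exclude a fixed minor.

Furthermore, we prove that a class of graphs excludes a vertex-minor if and only if its graph states exclude a minor.
Thus Geelen's simulation conjecture is the special case of graph states.
\end{abstract}

\section{Introduction}

The \emph{local complementation} at a vertex of a graph complements the subgraph induced on its neighbors.
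A \emph{vertex-minor} is a graph obtained by local complementations and vertex deletions.
Up to local complementations, there are three ways to remove a vertex~\cite{Bouchet88}.
Allys~\cite{Allys} and Kim and Oum~\cite{KimOum} studied the vertices of a prime graph at which two of the three ways keep the graph prime.
The three ways also describe the three Pauli measurements of a qubit in a graph state~\cite{HEB}.

Arbitrary one-qubit measurements on graph states can perform every quantum computation~\cite{RB}.
Geelen conjectured that they can be simulated classically in polynomial time once a vertex-minor is excluded; see McCarty~\cite[Section~1.4]{McCarty}.
Van den Nest, D\"ur, Vidal, and Briegel~\cite{VDVB} compared universality with classical simulation for general states, and gave a simulation for graphs of small rank-width.
Planar code states were simulated in~\cite{BR,BGL}, and circle graph states by Harrison, Iyer, Parekh, Thompson, and Zhao~\cite{Harrison} and by Hahn, McCarty, Poulsen Nautrup, and Claudet~\cite{Hahn}.
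Each of these algorithms uses a known structure of the state, either a tree-like decomposition or a Pfaffian formula.

We show that excluding a minor is enough by itself, for all states.
A \emph{tensor} on a finite set $V$ is a multilinear form $Z$ in vectors $x_v\in\mathbb C^{d_v}$, $v\in V$.
It has $\sum_v d_v$ \emph{variables}, and it is \emph{Boolean} if $d_v=2$ for all $v$.
A \emph{minor} of $Z$ on $Y\subseteq V$ is obtained by substituting a constant vector for each $x_v$ with $v\notin Y$, and a linear function of a new vector $y_v$ for each $x_v$ with $v\in Y$.
We say that $Z$ is \emph{$H$-free} if no minor of $Z$ equals $H$ after renaming the indices.

\begin{theorem}\label{thm:main}
For every Boolean tensor $H$, there is an integer $e$ such that every $H$-free tensor with $N\ge2$ variables is computed by an arithmetic circuit with at most $N^e$ gates.
\end{theorem}

The circuit can be found without any knowledge of the structure of the tensor.
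In algorithmic statements, all numbers lie in a fixed number field $\mathbb F\subseteq\mathbb C$ closed under conjugation.
A tensor has \emph{height} at most $b$ if its coefficients can be written with $b$ bits each over a common denominator of $b$ bits.

\begin{theorem}\label{thm:learn}
For every Boolean tensor $H$, there is a randomized algorithm with the following property.
Given an oracle evaluating an $H$-free tensor $Z$ with $N$ variables and height at most $b$, it runs in time polynomial in $N$, $b$, and $\log(1/\varepsilon)$.
With probability at least $1-\varepsilon$, it outputs a circuit for $Z$ that can be evaluated exactly in polynomial time.
\end{theorem}

We identify a quantum state with the tensor having the same coefficients.
Its nonzero minors are the states obtainable from it with positive probability by operations on single sites.
A family of tensors is \emph{universal} if every Boolean tensor is a minor of one of its members.
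A \emph{measurement-based computation} measures the sites one at a time, and the next site and its basis may depend on the earlier outcomes.

\begin{corollary}\label{cor:states}
In a family of quantum states that is not universal, every state has a description of polynomial size with the following property.
From the description and one outcome of measuring the state in the standard basis, every measurement-based computation on the state can be simulated with polynomially many arithmetic operations and random choices.
\end{corollary}

Jozsa and Linden~\cite{JL} and Vidal~\cite{Vidal} showed that a quantum circuit can be simulated if its intermediate states have little entanglement.
The next corollary allows highly entangled states, and needs neither a description nor a sample.

\begin{corollary}\label{cor:circuits}
Let $H$ be a Boolean tensor.
Consider quantum circuits of two-qubit gates, started in a standard basis state, in which the state after each gate is $H$-free.
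Their amplitudes can be computed, and their outputs can be sampled, in randomized polynomial time with exponentially small error.
\end{corollary}

We now return to graphs.
For a symmetric $d\times d$ matrix $A$ and a graph $G=(V,E)$, let
\[
Z_{G,A}=\sum_{\sigma:V\to\{0,\dots,d-1\}}\ \prod_{uv\in E}A_{\sigma(u)\sigma(v)}\prod_{v\in V}x_{v,\sigma(v)}.
\]
The \emph{graph state} $Z_G$ is the case $A=\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)$.
A graph state has infinitely many minors at each vertex.
We show that the three given by vertex-minors already decide universality.

\begin{theorem}\label{thm:graphs}
The graph states of a class of graphs are universal if and only if every graph is isomorphic to a vertex-minor of a member of the class.
\end{theorem}

In particular, circle graph states are not universal, even when efficiency is ignored.
This answers a question of Hahn et al.~\cite{Hahn}.
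Theorem~\ref{thm:graphs} also places Geelen's conjecture within the scope of Theorem~\ref{thm:learn}.

\begin{corollary}\label{cor:spin}
Let $\mathcal G$ be a class of graphs closed under induced subgraphs.
If $\{Z_{G,A}:G\in\mathcal G\}$ is not universal, then its members can be evaluated in randomized polynomial time.
Moreover, if $\mathcal G$ excludes a vertex-minor, then measurement-based computations on its graph states can be simulated in randomized polynomial time with exponentially small error.
\end{corollary}

We remark that universality as defined here puts no bound on the size of the resource or on the probability of success.
Hence we do not claim that universal families are hard to simulate.

To prove Theorem~\ref{thm:main}, we show that an $H$-free tensor satisfies differential equations expressing all derivatives of some bounded order by those of smaller order.
Solving for leading derivatives goes back to Riquier~\cite{Riquier}, and Draisma and Kuttler~\cite{DK} used vanishing determinants in a related way for tensors of bounded rank.
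For the corollaries, we combine learning with self-reduction as in Impagliazzo and Wigderson~\cite{IW}, and we sample by the method of Bravyi, Gosset, and Liu~\cite{BGL}.

The proof of Theorem~\ref{thm:graphs} rests on a quantity that is preserved by two of the three ways of removing each vertex.
Our use of signatures and perturbations of $4$-regular graphs follows McCarty~\cite{McCarty}, and the passage to spinors follows Harrison et al.~\cite{Harrison}.
A related quantity for signed graphs is studied in~\cite{BGMMW}, where a structure theorem of Geelen, McCarty, and Wollan for graphs with an excluded vertex-minor is announced.
We prove the structural statement that we need, Theorem~\ref{thm:structure}, from the grid theorem for vertex-minors.

Section~\ref{sec:pre} collects the known results that we use.
Section~\ref{sec:tensors} proves Theorems~\ref{thm:main} and~\ref{thm:learn} and can be read on its own.
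Sections~\ref{sec:legs}--\ref{sec:graphs} prove Theorem~\ref{thm:graphs}.
Section~\ref{sec:app} proves Corollaries~\ref{cor:states},~\ref{cor:circuits}, and~\ref{cor:spin}.

\section{Preliminaries}\label{sec:pre}

We write $X+y$ for $X\cup\{y\}$.

\paragraph*{Cut-rank}
For a graph $G=(V,E)$, the \emph{cut-rank} $\rho(X)$ is the rank over $\GF(2)$ of the $X\times(V-X)$ submatrix of the adjacency matrix.
It is symmetric and submodular.
The coefficients of $Z_G$, arranged as a matrix according to $(X,V-X)$, have rank $2^{\rho(X)}$~\cite{HEB}.
A set $Y\subseteq V$ is \emph{well-linked} if $\rho(X)\ge\min\{|X\cap Y|,|Y-X|\}$ for all $X\subseteq V$.
In that case $G$ has rank-width at least $|Y|/3$, provided that $|Y|\ge2$.

\begin{theorem}[Geelen, Kwon, McCarty, and Wollan~\cite{GKMW}]\label{thm:grid}
For every circle graph $H$, every graph of sufficiently large rank-width has a vertex-minor isomorphic to $H$.
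\end{theorem}

\paragraph*{Disjoint paths}
We will apply the following theorem to a line graph.

\begin{theorem}[Robertson and Seymour~{\cite[(5.3)]{RS}}]\label{thm:RS}
Let $X$ be a set of $2p$ vertices of a graph, and let $G_1,\dots,G_{3p}$ be disjoint connected subgraphs, pairwise joined by edges.
Suppose that no separation $(A,B)$ of order less than $2p$ has $X\subseteq A$ and $V(G_i)\cap A=\emptyset$ for some $i$.
Then the pairs of every pairing of $X$ are joined by disjoint paths.
\end{theorem}

\paragraph*{Spinors}
For a set $E$ of even size, let $\gamma_i$, $i\in E$, be anticommuting Hermitian involutions on a space of dimension $2^{|E|/2}$.
A vector $\psi$ in an eigenspace of $\prod_i\gamma_i$ is a \emph{pure spinor} if
\begin{equation}\label{eq:pure}
\sum_{i\in E}\gamma_i\psi\otimes\gamma_i\psi=0 .
\end{equation}
We use the following standard facts; see~\cite{Chevalley,Bravyi}.
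Pure spinors form a variety of dimension at most $|E|^2+1$.
They are closed under tensor products, and under contraction with a pure spinor on a subset of $E$.
For every perfect matching of $E$, the joint eigenvectors of the operators $\gamma_i\gamma_j$ of its pairs are pure.

\section{Tensors with an excluded minor}\label{sec:tensors}

Let $H$ be a Boolean tensor on $h$ indices, and put $c=h+2^h$ and $k=c+2^c$.
Let $Z$ be an $H$-free tensor on $V$ with $N$ variables.
Let $f$ be the polynomial obtained from $Z$ by setting $x_{v,0}=1$ for all $v$, and number its variables $1,\dots,N'$.
For a set $A$ of variables, let $f_A$ be the derivative of $f$ with respect to all variables in $A$.
Call $A$ \emph{rainbow} if its variables belong to distinct elements of $V$; otherwise $f_A=0$.
The derivative of $f_A$ with respect to $u$ is $f_{A+u}$ if $u\notin A$, and zero if $u\in A$.

For a rainbow set $M$ of size $c$, let $\Omega_M$ be the matrix with entries $f_{A+u}$.
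Its rows are indexed by the subsets $A$ of $M$, and its columns by the variables $u\notin M$ for which $M+u$ is rainbow.

\begin{lemma}\label{lem:rank}
At every point, $\Omega_M$ has rank less than $2^c$.
\end{lemma}
\begin{proof}
Suppose that the rank is $2^c$ at a point $p$.
Let $Y\subseteq V$ be the set of indices of the variables in $M$.
For $v\in Y$, let $e_v$ be the unit vector of the variable of $M$ at $v$, and substitute $x_v=y_{v,0}(1,p_v)+y_{v,1}e_v$.
For $v\notin Y$, substitute $x_v=(1,q_v)$.
We obtain a Boolean minor on $Y$ with coefficients $f_A(p_Y,q)$, $A\subseteq M$.
The Jacobian of this polynomial function of $q$ is $\Omega_M$.
Hence its image contains a nonempty Zariski-open set, and the minors of $Z$ are dense among the Boolean tensors on $Y$.

Write $Y=Y_0\cup\{u_1,\dots,u_{2^h}\}$, let $H_1,\dots,H_{2^h}$ be a basis of the Boolean tensors on $Y_0$, and let
\[
W=\sum_i H_i\,y_{u_i,1}\prod_{j\ne i}y_{u_j,0}.
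\]
Substituting $y_{u_i}=(1,s_i)$ in $W$ gives the linear isomorphism $s\mapsto\sum_is_iH_i$.
Take a minor $W'$ of $Z$ sufficiently close to $W$.
By the inverse function theorem, the same substitutions in $W'$ give all tensors on $Y_0$ in a neighborhood of $0$.
By scaling $y_{u_1}$ we obtain all tensors on $Y_0$, including $H$, a contradiction.
\end{proof}

A point $p$ is \emph{generic} if every subdeterminant of every $\Omega_M$ that vanishes at $p$ vanishes identically.
Generic points exist, as there are finitely many subdeterminants.
We order sets of variables first by size and then by $\sum_{u\in A}2^u$, and we denote this order by $\prec$.

\begin{lemma}\label{lem:pde}
Let $p$ be generic and let $B$ be a rainbow set of size $k$.
Then there is an identity
\[
\Delta_B\,f_B=\Theta_B,\qquad \Delta_B(p)\ne0,
\]
in which $\Delta_B$ and $\Theta_B$ are integer polynomials in the $f_A$ with $A\prec B$, of size bounded in terms of $c$.
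They can be found from the values $f_A(p)$ with $|A|\le c+1$.
\end{lemma}
\begin{proof}
Choose $M\subseteq B$ of size $c$ and consider $\Omega_M(p)$.
By Lemma~\ref{lem:rank}, some row $A$ is spanned by the earlier rows.
Since $|B-M|=2^c$, some column $u\in B-M$ is spanned by the earlier columns.
Take a largest nonsingular submatrix, possibly empty, within the rows before $A$ and the columns before $u$.
Let $\Delta_B$ be the corresponding subdeterminant of $\Omega_M$.
Adding the row $A$ and the column $u$ gives a matrix that is singular at $p$, so its determinant vanishes identically.

Differentiate this determinant with respect to all variables in $B'=B-(A+u)$.
One resulting term is $\Delta_Bf_B$.
Every other nonzero term is a product of derivatives indexed by disjoint unions $(A'+u')\cup B''$ with $A'\preceq A$, $u'\le u$, $B''\subseteq B'$, and $(A',u',B'')\ne(A,u,B')$.
All these sets precede $B$.
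\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a generic point $p$ and let $x$ be the input.
Following Strassen~\cite{Strassen}, we compute with power series in $s$ modulo $s^{N+1}$.
For the variable $u=(v,a)$, put
\[
q_u=\frac{p_u+s(x_{v,a}-p_u)}{1+s(x_{v,0}-1)},
\]
and let $q^{(j)}=(q_1,\dots,q_j,p_{j+1},\dots,p_{N'})$.
For $j=0,\dots,N'$, we compute $f_A(q^{(j)})$ for all $A$ with $|A|<k$.
For $j=0$ these are constants.

Suppose that they are known for $j$.
By Lemma~\ref{lem:pde}, we can compute $f_B(q^{(j)})$ for all $B$ of size $k$, in increasing order.
Here the constant term of $\Delta_B(q^{(j)})$ is the nonzero constant $\Delta_B(p)$, so its inverse is computed without division.
As $f$ is multilinear,
\[
f_A(q^{(j+1)})=f_A(q^{(j)})+(q_{j+1}-p_{j+1})\,f_{A+(j+1)}(q^{(j)})
\]
if $j+1\notin A$, and the value does not change if $j+1\in A$.

In the end we know $f(q^{(N')})\prod_v(1+s(x_{v,0}-1))$.
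This is a polynomial in $s$ of degree at most $N$, and its value at $s=1$ is $Z(x)$.
We used $O(N^{k+4})$ gates.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:learn}]
There are polynomially many subdeterminants, each of degree at most $2^cN$.
By the Schwartz--Zippel lemma~\cite{Schwartz}, a random integer point $p$ with $O(\log(N/\varepsilon))$ bits in each coordinate is generic with probability at least $1-\varepsilon$.
Each $f_A(p)$ is an alternating sum of $2^{|A|}$ values of $Z$.
Hence we can build the circuit above.
Every series in its evaluation is obtained from the series $q_u$ and $f_A(q^{(j)})$ by a bounded number of ring operations and inversions, apart from the last product.
These series have coefficients of polynomial bit length by the bound on the height, so the evaluation takes polynomial time.
\end{proof}

\section{Isotropic systems with legs}\label{sec:legs}

Let $K=\{0,\alpha,\beta,\gamma\}$ be the $2$-dimensional space over $\GF(2)$, where $\inn xy=1$ exactly when $x$ and $y$ are distinct and nonzero.
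A \emph{system} with a set $E$ of \emph{legs} and a set $V$ of \emph{vertices} is a subspace $L$ of $\GF(2)^E\oplus K^V$ with $L=L^\perp$.
The form is the sum of the dot product and the forms at the vertices.
We identify subsets of $E$ with vectors, and the \emph{legs of a vector} are those at which it is nonzero.
Every vector of $L$ has an even number of legs, so $E\in L$.
A system without vertices is a \emph{code}.
A \emph{summand} is a direct summand on a subset of $E\cup V$.

A \emph{transversal} $t$ of $X\subseteq V$ assigns a nonzero $t_v\in K$ to each $v\in X$.
A vector $x$ is \emph{compatible} with $t$ at $v$ if $x_v\in\{0,t_v\}$.
Let $L_t$ consist of the vectors of $L$ that are compatible at all of $X$.
Deleting the coordinates in $X$ from $L_t$ gives a system $L/t$, a \emph{minor} of $L$.
We call $t$ \emph{Eulerian} if the map $L_t\to L/t$ is injective.
Changing $t$ at a vertex in the support of a vector in the kernel reduces the kernel and keeps $L/t$.
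So every minor is given by an Eulerian transversal.

To \emph{close} two legs, we keep the vectors that agree on them and delete both coordinates.
\emph{Gluing} is a direct sum followed by closings.
For $X\subseteq V$, let $\rho(X)$ be $|X|$ minus the dimension of the space of vectors of $L$ supported on $X$.
Minors and closings do not increase $\rho$.

Systems without legs are the isotropic systems of Bouchet~\cite{Bouchet87,Bouchet88}; see~\cite[Section~3]{KimOum} for the following facts.
If $t$ is an Eulerian transversal of $V$, then each $v$ has a unique vector incompatible with $t$ exactly at $v$.
The supports of these vectors are the closed neighborhoods of a \emph{fundamental graph}.
Every graph $G$ is a fundamental graph of a system $L_G$, the fundamental graphs of minors of $L_G$ are the vertex-minors of $G$, and $\rho$ is the cut-rank.
In a minor removing one vertex $v\notin X$, the rank of $X$ is at least $\max\{\rho(X),\rho(X+v)\}-1$.

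\subsection{Wires}

A set of two legs that belongs to $L$ is a \emph{wire}, and such a set of four legs is a \emph{tetrad}.
Each wire spans a summand.
Let $\nm L$ be the number of legs in no wire.
We write $L\approx L'$ if the two systems agree after deleting wires and renaming legs.
Closing two legs gives a system $\approx L$ if one of them is in a wire, and otherwise it decreases $\nm L$.

For $P\subseteq V$, let $\Phi_L(P)$ be the maximum of $\nm{L/t}$ over the transversals $t$ of $V-P$.
An Eulerian transversal attaining it is \emph{$P$-optimal}.
We call $L$ \emph{Gaussian} if $\Phi_L(\emptyset)=0$.
Systems with at most four legs are Gaussian.
For Eulerian $t$, the \emph{wires of $t$} are the vectors of $L_t$ that map to wires of $L/t$.
A vertex \emph{lies on} such a vector if the vector is nonzero there.

\begin{lemma}\label{lem:two}
Let $t$ be $P$-optimal and let $y\notin P$.
Among the three transversals that agree with $t$ outside $y$, at least two are $P$-optimal.
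If $y$ lies on a wire of $t$, then all three are, and $y$ lies on the same number of wires of each, which is at most two.
\end{lemma}
\begin{proof}
Consider the minor on $P+y$ given by $t$.
If it has a nonzero vector supported on $y$, then this vector spans a summand.
Then the three minors coincide, two of the transversals are Eulerian, and $y$ lies on no wire of $t$.

Otherwise all three are Eulerian and have the same wires avoiding $y$.
If $y$ lies on wires $x$ and $x'$ of two different ones, then by orthogonality $x$ and $x'$ share exactly one leg, and $x+x'$ is a wire of the third.
In that case all three have the same number of wires through $y$, at most two.
In the remaining case at most one of the three has wires through $y$, and it is not $t$ by optimality.
\end{proof}

A nonempty set of transversals is \emph{thick} if each member can be changed, within the set, at any single prescribed vertex.
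Thus the $P$-optimal transversals form a thick set, and so do their restrictions to any subset.
Two $2$-subsets of $K-\{0\}$ meet.
By induction on the number of differences, any two thick sets of transversals of $X$ meet, and any two members of a thick set are joined within it by single changes.

So for $P\subseteq Q$, some $P$-optimal transversal restricts to a $Q$-optimal one.
It follows that
\begin{equation}\label{eq:four}
\Phi(P)\le\Phi(P+y)\le\Phi(P)+4 .
\end{equation}
Moreover, $\Phi(P+y)>\Phi(P)$ if and only if $y$ lies on a wire of some $P$-optimal transversal, and we then call $y$ \emph{reachable}.
Let $\cl(P)$ consist of $P$ and all vertices that are not reachable.
By the same argument $\Phi(\cl(P))=\Phi(P)$, and $\cl(P)$ is \emph{closed}, that is, equal to its own closure.

\begin{lemma}\label{lem:reach}
Let $t$ and $t^*$ be $P$-optimal.
By repeatedly changing $t$ at a vertex lying on one of its wires, we can reach a $P$-optimal transversal with the same wires as $t^*$.
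\end{lemma}
\begin{proof}
While a vertex $z$ with $t_z\ne t^*_z$ lies on a wire of $t$, change $t_z$ to $t^*_z$.
In the end every wire of $t$ is a wire of $t^*$, and their numbers are equal.
\end{proof}

\begin{lemma}\label{lem:block}
Let $B$ be the set of legs of some of the wires of a $P$-optimal transversal.
If $B\in L$, then $B$ is the leg set of a summand disjoint from $P$.
\end{lemma}
\begin{proof}
Call a wire with legs in $B$ a $B$-wire.
The $B$-wires sum to $B$, so every vertex lies on none or two of them.
By Lemmas~\ref{lem:two} and~\ref{lem:reach}, $B$ is covered by $B$-wires in every $P$-optimal transversal.
Let $W$ be the span of all these $B$-wires, and let $A$ be the set of vertices lying on them.

Let $y\in A$.
A wire through a vertex $z$ is the sum of wires with the other two values at $z$.
Hence the $P$-optimal transversals in which $y$ lies on a $B$-wire form a thick set.
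The same holds for wires outside $B$, if $y$ ever lies on one.
The two sets cannot meet, as $y$ never lies on three wires.
So $y$ lies only on $B$-wires.

For every $P$-optimal $t$, some vector of $W$ is incompatible with $t$ exactly at $y$.
This is clear if $y$ lies on a wire of $t$.
It is preserved by a change at a vertex $z\ne y$ on a wire, because if the vector is nonzero at $z$, then $z\in A$ and we can add a $B$-wire through $z$.
So it holds by Lemma~\ref{lem:reach}.
Thus $W$ is supported on $B\cup A$ and has dimension at least $|B|/2+|A|$, so it is a summand.
\end{proof}

\subsection{Chords and cuts}

Let $t$ be $P$-optimal.
A \emph{chord} of $y$ at $t$ is a vector of $L$ that vanishes on $P$, has at most two legs, and is incompatible with $t$ exactly at $y$.
Let $S_0(t)$ be the span of the vectors of $L_t$ that vanish on $P$ and have at most four legs.
Let $S(t)$ be the span of $S_0(t)$ and all chords at $t$.
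Two chords of $y$ are congruent modulo $S_0(t)$.

If $b$ is a chord of $y$ and $x\in L_t$, then $x_y\ne0$ if and only if $x$ and $b$ share exactly one leg.
To \emph{flip along $b$} is to replace $t_y$ by $t_y+b_y$, giving $t'$.
Adding $b$ to the vectors with $x_y\ne0$ maps $L_t$ onto $L_{t'}$.
So $t'$ is $P$-optimal, $L/t'$ is $L/t$ with the legs of $b$ exchanged, and $S_0(t)+\fr b=S_0(t')+\fr b$.

We call $y$ \emph{tame} if it has a chord at every $P$-optimal $t$, and its chords before and after a flip along a chord $b$ of another vertex are congruent modulo $S_0(t)+\fr b$.
We call $P$ \emph{stable} if every vertex outside $P$ is tame.
Tameness passes to every minor that contains $P+y$ and has the same value of $\Phi(P)$.

\begin{lemma}\label{lem:tame}
Every reachable vertex is tame. In particular, closed sets are stable.
\end{lemma}
\begin{proof}
First let $t'$ be obtained from $t$ by a change at a vertex $z$ on a wire.
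Let $W_z$ be the span of the wires through $z$ of the three transversals agreeing with $t$ outside $z$.
We claim that for each chord $b$ of a vertex $y$ at $t$, there is a chord $b^*$ of $y$ at $t'$ with $b+b^*\in S_0(t')+W_z$.

This is clear if $y=z$ or $b_z=0$.
Otherwise let $x$ and $x'$ be wires of $t$ and $t'$ through $z$.
If $y$ lies on $x$, then $b$ and $x$ share one leg, and we take $b^*=b+x$.
If $y$ lies on neither, then $b$ and $x+x'$ share one leg, and we take $b^*=b+x+x'$.
If $y$ lies only on $x'$, then $y$ has a chord $b^*$ at $t'$ by Lemma~\ref{lem:two}.
Both $b^*$ and $b+x+x'$ share exactly one leg with $x'$.
So their sum lies in $L_{t'}$ and has at most four legs, after adding $x'$ if necessary.
This proves the claim.

Let $W$ be the span of all wires of all $P$-optimal transversals.
By the claim, such changes preserve $S(t)$, so $W\subseteq S(t)$ for all $t$ by Lemma~\ref{lem:reach}.
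They also preserve $W+S_0(t)$.
A vertex on a wire has a chord in $W$.
Hence a reachable vertex $y$ has a chord $b\in W+S_0(t)$ at every $P$-optimal $t$.

Now let $t'$ arise by a flip along a chord $b'$ of another vertex.
Then $b,b'\in S(t')$, and one of $b$ and $b+b'$ is incompatible with $t'$ exactly at $y$.
Such a vector of $S(t')$ is congruent to a chord of $y$ modulo $S_0(t')$.
\end{proof}

Let $\eta=\inn{w}{\cdot}$ be a linear functional on $L$ with $\eta(E)=1$.
The \emph{cut} $L^\eta$ is the system with two new legs spanned by $(w,1,0)$ and the vectors $(x,\eta(x),\eta(x))$, $x\in L$.
It depends only on $\eta$, up to exchanging the new legs, and closing them gives $L$.
If $\eta$ is the coordinate of a leg $i$, then $i$ forms a wire with a new leg and $L^\eta\approx L$.
Otherwise $\nm{L^\eta}>\nm L$.
For Eulerian $t$, the minor $L^\eta/t$ is the cut of $L/t$ at the restriction of $\eta$ to $L_t$.

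\begin{lemma}\label{lem:stable}
Let $P$ be stable and let $t$ be $P$-optimal.
\begin{enumerate}[label=\rm(\roman*)]
\item Up to $\approx$, the system $L/t$ does not depend on $t$. We write $L\fr P$ for it, with its wires deleted.
\item A vector of $L/t$ sharing no leg with a chord at $t$ belongs to $L$. In particular, $\rho(P)\le\Phi(P)/2$.
\item Let $i$ be a leg in no wire or tetrad of $L/t$.
There is a unique functional $\eta$ on $L$ that vanishes on all chords at $t$ and is the coordinate of $i$ on $L_t$.
It has this form at every $P$-optimal transversal, and $\Phi_{L^\eta}(P')=\Phi_L(P')$ for all $P'\subseteq P$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $t'$ be $P$-optimal and differ from $t$ only at $y$, and let $b$ be a chord of $y$ at $t$.
If $t'_y=b_y$, then $b$ is a wire of $t'$, and Lemma~\ref{lem:two} gives a chord with the third value at $y$.
So $t'$ always arises by a flip, and (i) follows.

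The lift to $L_t$ of a vector as in (ii) vanishes on $V-P$.
The vectors of $L\fr P$ without legs form a space of dimension at least $|P|-\Phi(P)/2$.
This gives (ii).

In (iii), $L$ is the direct sum of $L_t$ and one chord for each vertex, and the coordinate of $i$ vanishes on $S_0(t)$.
So $\eta$ exists.
A flip preserves $S(t)$ by tameness, and it only exchanges two legs, so $\eta$ keeps its form.
Thus $L^\eta/t\approx L/t$ for all $P$-optimal $t$.
This thick set meets the restrictions of the $P'$-optimal transversals of $L^\eta$, which gives the last statement.
\end{proof}

We call the functionals in (iii) the \emph{leg functionals} of $P$.

\begin{lemma}\label{lem:span}
If $L$ has no nonzero summand without legs that is disjoint from $P$, then the spaces $L_t$ with $t$ $P$-optimal span $L$.
\end{lemma}
\begin{proof}
Suppose that $w\notin L$ is orthogonal to all of them.
For each $t$, the class $w+L$ contains a unique vector $w(t)$ that is supported on $V-P$ and compatible with $t$.
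Let $w(t)_y\ne0$, and let $t'$ be $P$-optimal and differ from $t$ only at $y$.
Then $b=w(t)+w(t')$ is a chord of $y$ without legs.

Write $y\to z$ if $y$ has a chord without legs that is nonzero at $z$.
If all vertices that can be reached from $y$ had such chords, then these chords would span a forbidden summand.
So there are $t$ and a path $y=y_0\to\dots\to y_r$ such that $w(t)_y\ne0$ and $y_r$ has no such chord.
Choose them with $r$ minimum.
Then $r\ge1$, $w(t)$ vanishes at $y_1$, and $b$ vanishes at $y_2,\dots,y_r$.
Passing to $t'$ changes the chords without legs only by adding $b$.
So $t'$ and $y_1\to\dots\to y_r$ contradict the choice of $r$.
\end{proof}

\section{Decomposing a system}\label{sec:decomp}

A system $F$ on $Q\subseteq V$ without wires is a \emph{fragment} of $L$ if $L/t\approx F$ for all $t$ in some thick set.
Since thick sets meet, $\Phi_F(P)=\Phi_L(P)$ for all $P\subseteq Q$.
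A fragment of a fragment is a fragment, and deleting a Gaussian summand from a fragment gives a fragment.
For every $Q$, the system $L\fr{\cl(Q)}$ is a fragment with $\Phi_L(Q)$ legs.
Up to $\approx$, it has every $L/t$ attaining $\Phi_L(Q)$ as a minor.

\begin{lemma}\label{lem:add}
Let $L_0$ be a minor of $L$ on $V-v$ with $\Phi_{L_0}(P)=\Phi_L(P)$, and let $F$ be a fragment of $L_0$ on $Q\supseteq P$.
\begin{enumerate}[label=\rm(\roman*)]
\item $\Phi_L(Q+v)\le\nm F+4$, and it is attained by a system having a minor $\approx F$.
\item Suppose that $F$ satisfies the hypothesis of Lemma~\ref{lem:span} and $\Phi_L(Q)>\nm F$.
Then $\Phi_L(Q)=\nm F+2$, and it is attained by a system $\approx F^\eta$ for some $\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\alpha$ be the value at $v$ giving $L_0$.
Choose $t$ in the thick set of $F$ that is $(Q+v)$-optimal in $L$ for (i), and that extends to a $Q$-optimal transversal of $L$ for (ii).
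Let $M=L/t$, so that $M/\alpha\approx F$.
If $M$ has a nonzero vector supported on $v$, then (i) is clear and (ii) does not arise.
Otherwise, let $r$ be the number of wires of $\alpha$ in $M$ on which $v$ lies.
For every $P$-optimal transversal $s$ of $F$, the transversal $(s,\alpha)$ is $P$-optimal in $M$.
So $r\le2$ by Lemma~\ref{lem:two}, which proves (i).

For (ii), let $\nm{M/\beta}=\Phi_L(Q)$, so that $r\ge1$.
Choose $b\in M$ with $b_v=\beta$.
We may assume that outside $v$ it consists of one leg of each of the $r$ wires and a vector $w$ on the legs and vertices of $F$.
The system $M/\beta$ is spanned by this restriction of $b$ and the vectors of $M/\alpha$ orthogonal to it.
If $r=1$, then $M/\beta\approx F^\eta$ for $\eta=\inn w\cdot$, as required.
If $r=2$, then for each $s$ as above, some wire of $(s,\beta)$ passes through $v$ and has its legs in the two wires.
Adding it to $b$ shows that $w$ is orthogonal to $F_s$.
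By Lemma~\ref{lem:span}, $w\in F$.
Then $M/\beta\approx F$, a contradiction.
\end{proof}

The pair $(L,P)$ is \emph{trivial} if $L$ is the direct sum of a system that contains $P$ and has exactly $\Phi_L(P)$ legs, and systems with at most four legs.
Triviality passes to minors with the same value of $\Phi(P)$.
For a $P$-optimal $t$, the pair is nontrivial if and only if
\begin{enumerate}[label=$(\ast)$]
\item some vertex lies on exactly one wire of $t$, or two vertices lie on two wires each and on three wires in total.
\end{enumerate}
Indeed, in a summand with at most four legs, each vertex lies on none or two of the wires.
Conversely, if $(\ast)$ fails, then the wires form groups of size at most two to which Lemma~\ref{lem:block} applies.

A fragment containing $P$ is \emph{reduced} if it has no summand with four legs disjoint from $P$.
If $F$ is reduced and $s$ is $P$-optimal in $F$, then by Lemma~\ref{lem:block}, every tetrad of $F$ is disjoint from the wires of $F/s$.

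\begin{proposition}\label{prop:grow}
If $(L,P)$ is nontrivial, then there is a closed set $Q\supseteq P$ such that $F=L\fr Q$ is reduced, $(F,P)$ is nontrivial, and $\nm F\le\Phi_L(P)+10$.
\end{proposition}
\begin{proof}
Let $\varphi=\Phi_L(P)$.
A \emph{seed} is a minor $M$ on a set $Q\supseteq P$ such that $\nm M=\Phi_L(Q)$, $\Phi_M(P)=\varphi$, and $(M,P)$ is nontrivial.
It suffices to find a seed with $\nm M\le\varphi+10$.
Indeed, we then pass to $L\fr{\cl(Q)}$, delete its summands with four legs disjoint from $P$, and take the closure again.
The last step creates no such summand, since summands pass to minors.

We use induction on $|V|$.
If $|V-P|\le2$, then $L$ is such a seed by~\eqref{eq:four}.
Otherwise, by $(\ast)$, there is a minor $L_0$ on some $V-v\supseteq P$ such that $\Phi_{L_0}(P)=\varphi$ and $(L_0,P)$ is nontrivial.
By induction, $L_0$ has a fragment $F$ on a set $Q\supseteq P$ such that $(F,P)$ is nontrivial and $\nm F\le\varphi+10$.
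Choose one with $Q$ minimal.
Then $F$ has no nonzero Gaussian summand disjoint from $P$.

By Lemma~\ref{lem:add}(i), we may assume that $\nm F>\varphi+6$.
If $\Phi_L(Q)=\nm F$, then $F$ gives a seed.
So by Lemma~\ref{lem:add}(ii), we may assume that $\Phi_L(Q)$ is attained by some $F^\eta$.
The pair $(F^\eta,P)$ is nontrivial, because otherwise closing the new legs would give $\nm F\le\varphi+6$.
By induction, $F^\eta$ has a closed set $Q'$ such that $F'=F^\eta\fr{Q'}$ is as in the proposition.

If $\Phi_L(Q')=\nm{F'}$, then $F'$ gives a seed.
Otherwise $Q'\ne Q$ and $\Phi_L(Q')\ge\nm{F'}+2$.
By Lemma~\ref{lem:stable}(ii), we can apply Lemma~\ref{lem:add}(ii) to the fragment $F\fr{\cl_F(Q')}$.
This gives $\Phi_F(Q')\ge\nm{F'}$.
For every $Q'$-optimal transversal $s$ of $F$, we now have $\nm{F/s}\ge\nm{F'}\ge\nm{F^\eta/s}$.
As $F/s$ is a closing of $F^\eta/s$, it follows that $F/s\approx F^\eta/s\approx F'$.
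So $F'$ is a fragment of $F$, contradicting the minimality of $Q$.
\end{proof}

\begin{theorem}\label{thm:decomp}
Let $\nu(\ell)=\ell+10\binom\ell4+10$.
Every system $L$ with $\Phi_L(\emptyset)\le\ell$ is obtained by gluing systems with at most $\nu(\ell)$ legs each, all but at most $\ell$ of which are Gaussian.
\end{theorem}
\begin{proof}
Cut $L$ as long as some cut keeps $\Phi(\emptyset)$ and increases $\nm L$.
This stops, since $\nm L\le\ell+4|V|$ by~\eqref{eq:four}.
As $\Phi(\emptyset)$ is additive over summands, it suffices to bound the number of legs when $L$ is indecomposable and has no such cut.
Then every leg functional of a closed set is the coordinate of a leg on all of $L$.
So for closed $P$ and $P$-optimal $t$,
\begin{enumerate}[label=$(\dagger)$]
\item a leg in no wire or tetrad of $L/t$ is a leg of no chord at $t$.
\end{enumerate}

Start with $P=\cl(\emptyset)$, so that $L\fr P$ has at most $\binom\ell4$ tetrads.
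If $(L,P)$ is trivial, then $L$ has at most $\max\{\Phi(P),4\}$ legs.
Otherwise take $Q$ and $F$ from Proposition~\ref{prop:grow}, and let $s$ be $P$-optimal in $F$.

Suppose that no vertex of $F$ lies on exactly one wire of $s$.
Then the nonempty set $B$ of legs of these wires belongs to $F$.
No tetrad of $F$ meets $B$, so $B\in L$ by $(\dagger)$ for $Q$ and Lemma~\ref{lem:stable}(ii).
By Lemma~\ref{lem:block}, $L$ has $|B|\le10$ legs.

Otherwise some chord at $s$ has exactly one leg outside the wires of $s$.
By $(\dagger)$ for $P$, this leg is in a tetrad of $L\fr P$.
That tetrad is not orthogonal to the chord, so $F$ has fewer tetrads than $L\fr P$.
We replace $P$ by $Q$ and repeat, at most $\binom\ell4$ times.
\end{proof}

\section{Codes and toroidal grids}\label{sec:torus}

For even $\kappa\ge4$, let $\mathcal D_\kappa$ be the code on $\kappa$ disjoint pairs of legs that is spanned by the unions of two pairs and by one set containing one leg of each pair.

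\begin{lemma}\label{lem:code}
For every even $\kappa\ge4$, there is $\ell$ such that every code $\mathcal C$ with $\nm{\mathcal C}\ge\ell$ can be turned into $\mathcal D_\kappa$ by repeatedly closing two legs that do not form a wire.
\end{lemma}
\begin{proof}
Closing a wire has the same effect as closing one of its legs with a third leg, so we may ignore the last condition.
The \emph{difference} of a pair of legs is its class modulo the code.
It suffices to reach $\kappa$ disjoint pairs with a common nonzero difference.
Indeed, we can then keep closing two other legs with another difference; if only two remain, they form a wire because $\kappa$ is even.
Suppose that such pairs never arise, and delete all wires.

Call a leg \emph{free} if it is in no tetrad.
Closing two free legs creates no wire and keeps all tetrads.
Any set of more than half of the legs supports a nonzero vector.
So if almost all legs are free, then some nonzero vector uses only free legs, and at most two thirds of them.
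Closing its legs two at a time eventually puts a free leg in a tetrad.
Repeating this, we reach a code without wires in which arbitrarily many legs are in tetrads.
Two tetrads through a leg share exactly two legs, so each leg is in at most $3\kappa$ tetrads.
Hence there are many disjoint tetrads $A_1,\dots,A_r$.

Next we close the other legs, without creating a wire inside any $A_i$ for as long as possible.
When we cannot continue, every pair of other legs has the difference of a pair in some $A_i$.
By orthogonality, pairs sharing a leg use the same $A_i$.
So at most four other legs remain, and closing them creates wires in fewer than $2\kappa$ of the $A_i$.

Identify the even subsets of $A_i$ modulo $A_i$ with $K$.
The code becomes an isotropic system on $r$ vertices, and its minors are obtained by closings.
A fundamental graph has at least $r-2\kappa$ vertices that are not isolated.
By Ramsey's theorem it has a large induced star, clique, or matching.
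A star or a clique has many twins, which give many pairs with a common nonzero difference.
A matching gives a direct sum of many copies of $\mathcal D_4$.
Gluing a pair of $\mathcal D_j$ to a pair of $\mathcal D_4$ gives $\mathcal D_{j+2}$.
In each case we have a contradiction.
\end{proof}

For a vertex $r$ of a $4$-regular graph $J$, identify the even sets of its four half-edges, modulo the set of all four, with $K$.
Let $N_r$ be the system with these four legs and the vertex $r$ that consists of the even sets together with their classes.
Gluing all $N_r$ along the edges gives an isotropic system $L(J)$.
Its minors correspond to pairing the half-edges at vertices, and its fundamental graphs are circle graphs~\cite{Bouchet88}.
If $J$ is connected, then $L(J)$ is the cycle space modulo the set of all edges.

Let $T=T_n$ be the $n\times n$ toroidal grid, where $n$ is large compared with all other parameters.
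Let $d(X)$ be the number of edges leaving $X\subseteq V(T)$.

\begin{lemma}\label{lem:iso}
There is a nondecreasing function $g$, independent of $n$, such that every $X\subseteq V(T)$ with $|X|\le n^2/2$ satisfies $|X|\le d(X)^2$ and $|X|\le g(\rho_{L(T)}(X))$.
\end{lemma}
\begin{proof}
At most $d(X)/2$ rows and columns are split by $X$.
If $d(X)<n$, then $X$ lies in the intersection of the split rows with the split columns, which gives the first bound.
Now choose $\Omega(d(X))$ pairwise distant edges leaving $X$, and let $x_i,x_i'\in L(T)$ be the two faces at the $i$th edge.
The products of $x_i$ and $x_j'$, restricted to $X$, form an identity matrix.
The restricted form has rank $2\rho(X)$ on $L(T)$, so $d(X)=O(\rho(X))$.
\end{proof}

A \emph{window} is a set $D$ of at most $n$ vertices such that $d(D')\ge d(D)$ whenever $D\subseteq D'$ and $|D'|\le n^2/2$.
By minimizing $d$, a small set $X$ lies in a window of size at most $16|X|^2$.
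By submodularity, this window can be chosen inside any given window containing $X$.
For windows $D\subseteq D'$, the graph $T-D$ is connected, and by Menger's theorem the edges leaving $D$ extend to edge-disjoint paths leaving $D'$.

A \emph{ring} is a row, a column, or the boundary of a square of side less than $n/2$.
Faces are rings.
Given a set of edges, a cycle is \emph{odd} if it contains an odd number of them.

\begin{lemma}\label{lem:rings}
For all $\kappa$ and $\delta$, there is $m$ such that every edge set with fewer than $\kappa$ odd faces differs by an edge cut from a set of at most $m$ edges, or has $\kappa$ odd rings at pairwise distance at least $\delta$.
\end{lemma}
\begin{proof}
By repeatedly merging nearby squares, we cover the odd faces by squares of a bounded side $r\ge\kappa\delta$ at pairwise distance more than $10r$.
If one square has an odd boundary, take concentric squares around it.
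Otherwise we can remove all odd faces by changing edges inside the squares.
The resulting set is an edge cut, or makes all rows odd, or makes all columns odd.
In the last two cases take rows or columns avoiding the squares.
\end{proof}

When edges have labels in a vector space $\Gamma$ over $\GF(2)$, the label of a trail is the sum of the labels of its edges.

\begin{lemma}\label{lem:route}
For every $k$, there is $\delta$ with the following property.
Let $D$ be a window with $|D|\le k$, and let $T$ be labeled in a space $\Gamma$ of dimension at most $k$.
Let $J$ be formed by pairing the half-edges leaving $D$ and those of at most $k$ new vertices of degree four.
Suppose that some rings, at distance at least $\delta$ from each other and from $D$, have labels forming $|E(J)|$ bases of $\Gamma$.
Then we can obtain $J$ by pairing half-edges at vertices outside $D$, without creating a closed trail, and with arbitrary prescribed labels on all edges but one.
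\end{lemma}
\begin{proof}
On each ring choose two nonadjacent vertices, opposite corners if it is a square.
Choose the vertices of $J$ far from each other, from $D$, and from the rings.
Let $X$ consist of $D$ and the chosen vertices.
Let $T'$ be $T$ without the edges of the rings, and let $2p$ edges of $T'$ leave $X$.
Each deleted edge has a detour of length three, and each edge is in at most two detours.
So $T'$ is connected and its edge cuts are smaller by a factor of at most three.

Take $3p$ edge-disjoint unions of a row and a column in $T'-X$; they pairwise meet.
Suppose that a set $X'\supseteq X$ avoids one of them and is left by fewer than $2p$ edges of $T'$.
Then $|X'|\le36p^2$ by Lemma~\ref{lem:iso}.
If $\delta$ is large, then the components of $X'$ meeting $D$ are left by at least $d(D)$ edges.
The other edges leaving $X$ start long edge-disjoint straight paths far from $D$, each of which leaves $X'$.
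This is a contradiction.
By Theorem~\ref{thm:RS} in the line graph, every pairing of the edges leaving $X$ is realized by edge-disjoint trails in $T'$ with no inner vertex in $X$.
The unused edges form closed trails, which we splice into these trails.

At the unchosen vertices of each ring, follow the ring.
Each ring becomes two parallel edges whose labels differ by the label of the ring.
Route every edge of $J$ but one through its own basis of rings, and route the last edge through all rings.
Choosing which parallel edge each of them uses gives the prescribed labels.
\end{proof}

For systems $L$ and $L'$ on the same set, the \emph{label} of $x\in L'$ is its class in $\Gamma=L'/(L\cap L')$.
If $L'=L(T)$, then these labels come from labels on the edges.

\begin{lemma}\label{lem:label}
Let $t$ be Eulerian for $L'$, and suppose that every label occurs in $L'_t$.
Then $x\in L'_t$ restricts to a vector of $L/t$ if and only if its label is zero.
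\end{lemma}
\begin{proof}
Suppose that $y\in L_t$ has the same restriction as $x$.
Then $y$ is orthogonal to $L'_t+(L\cap L')=L'$.
So $y\in L'$, and $y=x$ as $t$ is Eulerian.
The converse is clear.
\end{proof}

\section{Graphs with an excluded vertex-minor}\label{sec:graphs}

\begin{lemma}\label{lem:tie}
Let $k$ be given, let $n$ be large, and let $Y$ be a sufficiently large well-linked set of $G$.
Then $L_G$ has a minor isomorphic to $L(T_n)$, on a set $R$, such that every $X$ with $\rho(X)\le k$ and $|X\cap Y|\le k$ has $|X\cap R|\le g(\rho(X))$.
\end{lemma}
\begin{proof}
Pass to a minimal minor $L$, on $V\supseteq Y$, in which $Y$ is well-linked, and find $R$ by Theorem~\ref{thm:grid}.
If the conclusion fails, then by Lemma~\ref{lem:iso}, some $X\subseteq V-Y$ with $\rho(X)\le2k$ contains all but $g(k)+k$ vertices of $R$.

Let $v\in X$.
By minimality, there are $A\subseteq V-X$ and $S\subseteq X-v$ such that both $S$ and $S+v$ minimize $S'\mapsto\rho(A\cup S')$ over the subsets of $X$.
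Write $[A]$ for the image of $K^A$ in $K^V/L$.
Then
\[
\rho(A\cup S')=\rho(A)+\rho(S')-\dim([A]\cap[S']).
\]
So the minimizers depend only on $[A]\cap[X]$, a subspace of $[V-X]\cap[X]$, which has dimension at most $4k$.
They have rank at most $4k$ and are closed under unions and intersections.
Each contains at most $g(4k)$ vertices of $R$, or all but at most $g(4k)$.
So $v$ is in the union of those of the first kind or outside the intersection of those of the second kind.
For each subspace, this leaves at most $2g(4k)$ choices of $v\in R$.
This is impossible for large $n$.
\end{proof}

\begin{theorem}\label{thm:structure}
For every graph $H$ with $h$ vertices, there is $q$ with the following property.
Let $G$ have no vertex-minor isomorphic to $H$, and let $Y$ be a sufficiently large well-linked set of $G$.
Then there is an isotropic system $L'$ with $\dim L'/(L_G\cap L')\le h$ that is obtained by gluing systems, each with at most $q$ legs and at most $q$ vertices of $Y$, all but at most $q$ of which are Gaussian.
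\end{theorem}
\begin{proof}
Let $L=L_G$ and $V=V(G)$.
We choose even numbers $\kappa_a$ and $n_a$ for $a=h,h-1,\dots,0$ in this order, each large compared with the previous ones.
Let $R_0$ be given by Lemma~\ref{lem:tie} for $n=n_0$, where $k$ is large compared with $\kappa_0$.
A \emph{model of rank $a$} is a minor $L_1$ of $L$ on a subset of $R_0$, identified with the vertices of $T_{n_a}$, with two properties.
First, $\Gamma=L(T_{n_a})/(L_1\cap L(T_{n_a}))$ has dimension $a$.
Second, every hyperplane of $\Gamma$ misses the labels of at least $\kappa_a$ faces.
A model of rank $0$ exists.
In a model, we can greedily choose pairwise distant faces whose labels form many bases.

\claim{I} There is no model of rank $h$.

Let $\lambda_1,\dots,\lambda_h$ be a basis of $\Gamma$.
By Lemma~\ref{lem:route} we obtain a cycle of vertices $y_i$ and $y_{ij}$, $i<j$, with a loop of label $\lambda_i$ at $y_i$ and a loop of label $\lambda_i+\lambda_j$ at $y_{ij}$.
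By Lemma~\ref{lem:label}, a sum of loops lies in the corresponding minor of $L$ exactly when its label is zero.
So the values of the loops at the $y_i$ extend to an Eulerian transversal.
In its fundamental graph, $y_{ij}$ is adjacent exactly to $y_i$ and $y_j$.
Local complementations at the $y_{ij}$ now give $H$, which proves Claim~I.

\medskip
Fix a model $L/t^0$ of maximum rank $a<h$, on a set $R$, where $t^0$ is an Eulerian transversal of $U=V-R$.
Let $T=T_{n_a}$.
For $v\in U$, choose $b_v\in L$ incompatible with $t^0$ exactly at $v$.
Represent its restriction to $R$ by a set $s_v$ of half-edges, even at each vertex.
Let $E_v$ be the set of edges with exactly one half in $s_v$, and make these choices with $|E_v|$ minimum.
The possible sets $E_v$ are the representatives of the functionals $\inn{s_v}\cdot+\omega$ on $L(T)$, where $\omega\in\Gamma^*$.

\claim{II} There is $m$, depending only on $n_{a+1}$, such that $|E_v|\le m$ for all $v$.

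Suppose that $E_v$ is large, and replace $t^0_v$ by the value of $b_v$ at $v$.
The new minor meets $L(T)$ in the common kernel of $\inn{s_v}\cdot$ and $\Gamma^*$, so its label space $\Gamma'$ has dimension $a+1$.
Let $\kappa$ be large compared with $n_{a+1}$.
If every nonzero functional on $\Gamma'$ has at least $\kappa$ odd faces, then we greedily find distant faces forming many bases of $\Gamma'$.
Otherwise some $\sigma\notin\Gamma^*$ has fewer than $\kappa$ odd faces.
Then we first choose distant faces forming many bases of $\ker\sigma$, and next $\sigma$-odd rings far from them by Lemma~\ref{lem:rings}.
In both cases, Lemmas~\ref{lem:route} and~\ref{lem:label} with $J=T_{n_{a+1}}$ give a model of rank $a+1$.
This proves Claim~II.

\medskip
Let $\Lambda$ be the system with vertex set $U$, whose legs are the half-edges of $T$, spanned by the following vectors.
For $v\in U$, the vector $z_v$ has legs $s_v$ and agrees with $b_v$ on $U$.
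For an edge $e$, the vector $z_e$ has the halves of $e$ as legs, has the value $t^0_v$ at each $v$ with $e\in E_v$, and is zero elsewhere.
Let $L'$ be obtained by gluing all $N_r$, $r\in R$, to $\Lambda$.
Then $L'/t^0=L(T)$, every $b_v$ lies in $L'$, and $L'/(L\cap L')=\Gamma$.
We will decompose $L'$.

The \emph{zone} of $P\subseteq V$ consists of $P\cap R$ and the ends of the edges in $E_v$ for $v\in P\cap U$.
Let $U_D$ be the set of vertices of $U$ whose zone lies in $D$.
For $C\subseteq U$, let $\Lambda[D,C]$ be obtained from $\Lambda$ by applying $t^0$ outside $C\cap U_D$ and gluing the $N_r$ with $r\in D$.
The edges of $T-D$ are wires of it.
For windows $D\subseteq D'$ we have the following.
\begin{enumerate}[label=\rm(W\arabic*)]
\item\label{W1} $\Lambda[D',C]$ has a minor $\approx\Lambda[D,C]$, obtained by following edge-disjoint paths from $D$.
\item\label{W2} If $C\subseteq U_D$ and $P\subseteq D\cup C$, then $\Phi(P)$ is no larger in $\Lambda[D',C]$ than in $\Lambda[D,C]$. This also holds for $D'=R$.
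\end{enumerate}
From now on, \emph{bounded} means bounded independently of $n_a$ and $G$.
Later we replace $\Lambda$ by cuts at functionals that vanish on $z_e$ for the edges of $T-D_0$, where $D_0$ is a bounded window, and we then consider only windows containing $D_0$.
Statements~\ref{W1}, \ref{W2}, and Claim~III hold in that setting as well.
At present $D_0=\emptyset$.

\claim{III} Let $D$ be a window and let $\varphi$ be bounded.
\begin{enumerate}[label=\rm(\alph*)]
\item If $\Phi(P)\le\varphi$ in $\Lambda[D,C]$, then the zone of $P$ has size bounded in terms of $\varphi$ and $m$.
\item If $\Phi(P)>\varphi$ in $\Lambda[D,C]$, then the same holds for a window inside $D$ whose size is bounded in terms of $\varphi$, $m$, $|D_0|$, and the size of the zone of $P$.
\end{enumerate}

For (a), we may assume that $P$ is closed, so that $\rho(P)\le\varphi/2$.
Then $|P\cap R|\le g(\varphi)$, and $P\cap U$ has rank at most $\varphi+g(\varphi)$ in the minor of $L'$ on $R\cup(C\cap U_D)$.
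Each vector supported on $P\cap U$ gives its own dependency among the sets $E_v$ modulo edge cuts.
So for $v\in P\cap U$, we can write $E_v$ as an edge cut plus a sum of members of a fixed list of at most $\varphi+g(\varphi)$ such sets.
The small side of this edge cut is bounded by Lemma~\ref{lem:iso}.
By the minimality of $E_v$, each of its components meets an edge from the list.
So $E_v$ is within bounded distance of the list, proving (a).

For (b), delete vertices outside $P\cup U_{D_0}$ from $C$ as long as $\Phi(P)>\varphi$, and let $C'$ be the set of such vertices that remain.
By~\ref{W2}, it suffices to bound the zone of $C'$.
So let $y,y'\in C'$ be distinct.
Choose a $(P+y+y')$-optimal transversal that is also $P$-optimal for $C-\{y,y'\}$, and extend it by $t^0$.
By~\eqref{eq:four} for $C-\{y'\}$, all but $\varphi+4$ legs are in wires avoiding $y$, and the same holds for $y'$.
Hence $\Phi(P)\le2\varphi+8$.
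By Lemma~\ref{lem:two} and minimality, no vertex of $C'$ is reachable.
So (a) applies to $\cl(P)\supseteq C'$, which proves Claim~III.

\claim{IV} Let $\ell$ be given by Lemma~\ref{lem:code} for $\kappa_{a+1}$.
Then $\Phi(\emptyset)\le\ell$ in $\Lambda[D,U]$ for every window $D$.

Suppose not.
By Claim~III, we may assume that $|D|$ is small compared with $\kappa_a$.
An optimal transversal gives a code on the edges leaving $D$, and Lemma~\ref{lem:code} turns it into $\mathcal D_{\kappa_{a+1}}$.
Use Lemma~\ref{lem:route} to make these closings and to build $T'=T_{n_{a+1}}$, with the pairs of $\mathcal D_{\kappa_{a+1}}$ inserted into a set $\Sigma$ of distant edges.
Prescribe the labels so that each element of a basis of $\Gamma$ is the label of $\kappa_{a+1}$ faces avoiding $\Sigma$.
The resulting transversal $t$ is Eulerian for $L'$, because we closed no wire, we created no closed trail, and $T'-\Sigma$ is connected.

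Let $\sigma(x)$ be the parity of $x\in L(T')$ on $\Sigma$.
The system $L'/t$ contains $\ker\sigma$.
A vector of $\mathcal D_{\kappa_{a+1}}$ with one leg in each pair extends to a vector $z\in L'/t$ with $\inn z\cdot=\sigma$ on $L(T')$.
By adding faces, we may assume that $z$ has label zero, so that $z\in L/t$.
By Lemma~\ref{lem:label}, $(L/t)\cap L(T')$ consists of the vectors of $\ker\sigma$ with label zero.
So $L/t$ is a model of rank $a+1$, a contradiction.
This proves Claim~IV.

\medskip
Let $\Phi^C(P)$ be the maximum of $\Phi(P)$ in $\Lambda[D,C]$ over all windows $D$ containing the zone of $P\subseteq R\cup C$.
If it is bounded, then by Claim~III and~\ref{W1} it is attained in a bounded window and in all larger ones.
Call $P$ \emph{$C$-closed} if it is maximal with its value of $\Phi^C$.
Then each other vertex is reachable in some bounded window and in all larger ones.
By Lemma~\ref{lem:tame} and~\ref{W1}, $P$ is stable in every bounded window attaining $\Phi^C(P)$.
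These windows have a common fragment $F$ on $P$.
By Claim~III(b), $\Phi^C(P')=\Phi_F(P')$ for all $P'\subseteq P$.

\claim{V} For every $j$, there is a $U$-closed set $P$, with $\Phi^U(P)$ bounded, whose fragment has at least $j$ legs in no tetrad.

Start with a $U$-closed set $P$ with $\Phi^U(P)\le\ell$.
It suffices to find a $U$-closed set $Q\supseteq P$ whose fragment $F$ is reduced, has at most $\Phi^U(P)+10$ legs, and makes $(F,P)$ nontrivial.
Indeed, replacing $P$ by $Q$ increases the number of legs and does not increase the number of legs in tetrads, so we can repeat.

Let $D$ be a bounded window attaining $\Phi^U(P)$.
We find such a $C$-closed set $Q$ for every $C\supseteq U_D$ by induction on $|C|$.
For this it is enough to find, in some window, a seed on a set $Q$ that attains a bounded value $\Phi^C(Q)$.
We then enlarge $Q$ to a $C$-closed set, apply Proposition~\ref{prop:grow} to its fragment, and enlarge the result to a $C$-closed set again.

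For $C=U_D$, add two adjacent distant vertices to $D$, giving a window $D'$.
By $(\ast)$ and~\ref{W2}, $\Lambda[D',C]$ itself is such a seed.
Given $Q$ for $C$, Lemma~\ref{lem:add}(i) applies in all sufficiently large bounded windows.
With Claim~III(b), it shows that $\Phi^{C+v}(Q+v)\le\Phi^U(P)+14$ and that this value is attained by a seed.
The bounds do not grow with $C$, and Claim~V follows.

\medskip
Apply Claim~V with $j=2\ell+\nu(\ell)+12$, and let $D_0$ be a bounded window attaining $\Phi^U(P)$.
For a window $D$, each vector of $\Lambda[D,U]$ comes from a unique vector of $\Lambda$.
So we identify $\Lambda[D,U]$ with the subspace $\Lambda_D$ of vectors that are compatible with $t^0$ outside $U_D$ and even at each vertex of $D$.

\claim{VI} Every leg functional of $P$ on $\Lambda_{D_0}$ extends to a functional $\eta$ on $\Lambda$ that is a leg functional on $\Lambda_D$ for all windows $D\supseteq D_0$ up to any given bounded size.

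Let $D_0\subseteq D\subseteq D'$ be bounded windows, and let $\eta$ be the leg functional on $\Lambda_D$ of a leg $i$ at $t$.
Extend $t$ to $t'$ as in~\ref{W1}, and let $\eta'$ be the leg functional on $\Lambda_{D'}$ of the leg corresponding to $i$.
The space $\Lambda_D\cap\Lambda_{D'}$ is spanned by $(\Lambda_{D'})_{t'}$ and one chord for each vertex of $(D'\cup U_D)-P$.
For a vertex of $D\cup U_D$, take a chord at $t$ and extend its legs along the paths.
For a vertex of $D'-D$, follow its two trails outward, or take a closed trail if one trail visits it twice.
As $\eta$ vanishes on $z_e$ for the edges of $T-D$, it agrees with $\eta'$ on all these vectors.
Moreover, $\eta'$ is the only leg functional agreeing with $\eta$ on $\Lambda_D\cap\Lambda_{D'}$, since a leg functional is determined on $(\Lambda_{D'})_{t'}$.

So the given functional determines a leg functional $\eta_D$ for each bounded $D\supseteq D_0$.
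By uniqueness, $\eta_D$ and $\eta_{D'}$ agree on $\Lambda_D\cap\Lambda_{D'}$ when $D\subseteq D'$.
For $v\notin U_{D_0}$, define $\eta(z_v)=\eta_D(z_v)$ for any bounded $D$ with $v\in U_D$.
Since $\Lambda_D$ is spanned by $\Lambda_D\cap\Lambda_{D_0}$ and such vectors $z_v$, any linear extension proves Claim~VI.

\medskip
Replace $\Lambda$ by $\Lambda^\eta$.
By Lemma~\ref{lem:stable}(iii), this keeps $\Phi(\emptyset)$ and $\Phi(P)$ in bounded windows.
Reachable vertices remain reachable, so $P$ remains stable there.
We do this for $j$ legs in turn.
Afterwards, $\Lambda[D_0,U]$ has a minor in which $j$ new legs form wires with distinct edges leaving $D_0$.

\claim{VII} Let $U_{D_0}\subseteq C$.
If $2\rho(X)<j-2$ in $\Lambda[R,C]$, then $|X\cap R|\le g(\rho(X))$.

Otherwise $R-X$ lies in a bounded window $D\supseteq D_0$.
There is a minor on $R-D$ in which the $j$ new legs are attached to the connected graph $T-D$.
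Every even subset of these legs is the leg set of a vector of this minor.
So the form restricted to the legs, and hence the form restricted to $R-D$, has rank at least $j-2$.
Thus $2\rho(X)\ge j-2$, which proves Claim~VII.

\medskip
The proof of Claim~III used that $D$ is a window only to know that $P\cap R$ is the smaller side.
By Claim~VII, it therefore applies to $D=R$, $C=U$, $P=\emptyset$, and $\varphi=\ell$.
Hence $\Phi(\emptyset)\le\ell$ in $\Lambda[R,U]$.
Apply Theorem~\ref{thm:decomp} to $\Lambda[R,U]$ and close the new legs.
This expresses $L'$ as a gluing of systems with at most $\nu(\ell)$ legs, all but $\ell$ of them Gaussian.

Let $X$ be the vertex set of one of them.
It has rank at most $\nu(\ell)/2$ in $\Lambda[R,U]$, so $X\cap R$ is bounded by Claim~VII.
In $G$ it has cut-rank at most $q=\nu(\ell)+h$.
If $|X\cap Y|>q$, then $|Y-X|\le q$ as $Y$ is well-linked.
Then $|R-X|\le g(q)$ by Lemma~\ref{lem:tie}, a contradiction.
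We take the largest $q$ over all $a<h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graphs}]
The graph state of a vertex-minor of $G$ is a minor of $Z_G$~\cite{HEB}, and every Boolean tensor is a minor of a graph state~\cite{RB}.
This gives one direction.

Suppose that the class excludes a graph with $h$ vertices, and let $c$ be large.
We show that for every $G$ in the class and every set $Y$ of $c$ vertices, the Boolean minors of $Z_G$ on $Y$ lie in a proper subvariety of $\mathbb C^{2^c}$.
This suffices, since countably many proper subvarieties do not cover the space.
If $Y$ is not well-linked, then for some partition of $Y$, none of these minors has a coefficient matrix of full rank.
So we may apply Theorem~\ref{thm:structure}.

Assign the operators $\gamma_i$ to legs and the Pauli matrices to the nonzero elements of $K$.
Each vector gives an operator up to a scalar, and the operators of a system commute.
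Their joint eigenvectors, the \emph{states} of the system, form a basis, and $Z_G$ is a state of $L_G$.
It lies in a joint eigenspace of $L_G\cap L'$, so it is a linear combination of at most $2^h$ states of $L'$.
These differ from each other by Pauli matrices.
One of them is obtained by contracting a tensor product of states $\psi_1,\psi_2,\dots$ of the glued systems with a state of the perfect matching that glues them.

Consider a Gaussian system with state $\psi_i$, and contract each of its vertices with a vector.
If all these vectors are eigenvectors of Pauli matrices, then the result is zero or a state of a code spanned by wires, so it is pure.
Equation~\eqref{eq:pure} is homogeneous of degree two in each of the vectors, and a binary quadratic form vanishing on the six eigenvectors is zero.
So the result is pure for all vectors.

At most $c+q$ of the glued systems meet $Y$ or are not Gaussian.
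After contracting $V-Y$, each of them gives a vector with at most $2^{2q}$ coordinates.
All other systems, together with the matching, give one pure spinor on at most $q(c+q)$ legs.
The linear maps at $Y$ have $4c$ parameters.
So the minors on $Y$ lie in a variety of dimension $O(c^2)$, which is less than $2^c$.
\end{proof}

\section{Proofs of applications}\label{sec:app}

\begin{proof}[Proof of Corollary~\ref{cor:states}]
The family is $H$-free for some Boolean tensor $H$.
The description is the circuit of Theorem~\ref{thm:main}, which computes the amplitude of every product vector.
We keep a product vector consisting of the outcomes at the measured sites and standard basis vectors at the other sites.
We maintain that each such vector occurs with probability equal to its squared absolute amplitude.
This holds for the given sample.

To measure a site, replace its vector by a vector of the required basis, chosen with probability proportional to the resulting squared absolute amplitude.
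The sum of these numbers is the same for every orthonormal basis at that site, so the invariant is kept.
Summing over the unmeasured sites shows that the outcomes have the correct distribution.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:circuits}]
Let $Z_i$ be the state after $i$ gates; it has polynomial height.
Each value of $Z_{i+1}$ is a known linear combination of four values of $Z_i$.
So a circuit for $Z_i$ is an oracle for $Z_{i+1}$, and Theorem~\ref{thm:learn} gives a circuit for $Z_{i+1}$.
The new circuit depends only on values of $Z_{i+1}$, so the sizes do not accumulate.
To sample, keep a standard basis vector and choose its two affected bits again after each gate, as in the preceding proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:spin}]
We have $Z_{G,A}(x)=\sum_a x_{v,a}\,Z_{G-v,A}(x^{(a)})$, where $x^{(a)}$ is obtained by multiplying $x_{u,b}$ by $A_{ab}$ for each neighbor $u$ of $v$.
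So we can add the vertices one at a time and apply Theorem~\ref{thm:learn} at each step.
If $\mathcal G$ excludes a vertex-minor, then this applies to its graph states by Theorem~\ref{thm:graphs}.
Measuring a graph state in the standard basis gives a uniformly random string, so the proof of Corollary~\ref{cor:states} completes the simulation.
\end{proof}

\end{document}
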